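\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Oc{\mathcal{O}}
\def\mf{\mathfrak{m}}
\def\d{\partial}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Res{\operatorname{Res}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title{Regluing of branched minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Regluing cuts a plane along arcs and pastes the banks together in a new way.
We apply it to a branch point of a minimal surface in $\R^n$, and obtain a necessary and
sufficient condition for a neighborhood of this point to be a least area disk.
We also answer a question of B.~White: every $\R^n$, $n\ge4$, contains an area minimizing
surface with a true branch point that is not a complex curve.
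\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and main results}
Take a minimal surface in $\R^n$, given by a non-constant conformal harmonic map $X$ defined near $0\in\C$.
Does a small piece of it have least area?
Set $D_r=\{|z|\le r\}$.
Let us say that $X$ is {\em minimizing among disks} if, for some $r>0$, no disk with the same boundary
has smaller area than $X|_{D_r}$.
If oriented surfaces of every genus are allowed to compete, we say that $X$ is {\em minimizing among all surfaces}.

An immersion has both properties, so the question is about {\em branch points}, where $dX(0)=0$.
We call a branch point {\em false} if $X$ is a branched covering of an immersed surface, and {\em true} otherwise.
In $\R^3$, a true branch point is never minimizing, by the work of Osserman \cite{Osserman},
Alt \cite{Alt} and Gulliver \cite{Gulliver}.
In $\R^4=\C^2$, the cusp $z\mapsto(z^2,z^3)$ is minimizing, as is every complex curve,
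by the theorem of Wirtinger and Federer \cite{Federer}.
Micallef and White \cite{MW} found a constraint valid in all dimensions:
at a minimizing branch point, the difference of two sheets has a leading term $\Re(cz^p)$
with an isotropic vector $c\in\C^n$.
Thus the surface must resemble a complex curve at the order where its sheets separate.
In the discussion of branch points in \cite{White}, White poses the following open question.
Must a connected least area surface with a true branch point actually be a complex curve, for some orthogonal complex structure?
The answer is no.

\begin{theorem}
\label{t_white}
For every $n\ge4$, there is an injective minimal disk in $\R^n$ with a true branch point
that is minimizing among all surfaces, lies in no hyperplane,
and is not a complex curve for any orthogonal complex structure.
For $n=4$, one can take
$$
X(z)=(z^2-4\bar z^9,\ z^3+3\bar z^8).
$$
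\end{theorem}

We would also like to know exactly which branch points are minimizing.
The second variation does not tell this, because a branch point can be moved at almost no cost.
We will move it by a surgery and compute the cost.
The surgery is {\em regluing}, which Timorin \cite{Timorin} introduced to move critical values of rational functions.
Its model is the map $j(z)=\sqrt{z^2-t}$, which opens a slit and closes it in the transverse direction.
Although $j$ is discontinuous, the composition of $z^2$ with $j^{-1}$ extends to the polynomial $\zeta^2+t$.
We reglue the domain of a minimal surface in the same way.
One complex coordinate of the surface then extends across the cut, and the others in general do not.
The change in area is governed by this defect.

Here is the resulting criterion.
Assume that $X(0)=0$, and write $X=\Re\Phi$, where
$$
\Phi(z)=\sum_{i\ge m}c_iz^i,\qquad c_i\in\C^n,\quad c_m\ne0,\qquad \Phi'\cdot\Phi'=0 .
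$$
The dot always denotes the complex bilinear product.
The number $m\ge2$ is the {\em multiplicity} of the branch point.
Choose a linear functional $\lambda$ with $\lambda(c_m)\ne0$, and change the coordinate $z$ so that $\lambda\circ\Phi=z^m$.
We then say that $\Phi$ is in {\em normal form}.
For $t=(t_2,\dots,t_m)\in\C^{m-1}$, set
$$
f_t(\zeta)=\zeta^m+t_2\zeta^{m-2}+\dots+t_m .
$$
Expand $f_t^{i/m}$ at infinity as $F_i+R_i$, where $F_i=\zeta^i+\cdots$ is a polynomial and $R_i=O(1/\zeta)$.
Let $w_{il}(t)$ be the coefficient of $1/\zeta$ in $R_iF_l'$.
This is a polynomial in $t$ that does not depend on the surface.
Define
\begin{equation}
\label{e_WB}
W(t)=\sum_{i,l}(c_i\cdot c_l)\,w_{il}(t),\qquad B_j(t)=\sum_i c_i\,w_{ij}(t).
\end{equation}

\begin{theorem}
\label{t_crit}
The surface $X$ is minimizing among disks if and only if there is a constant $C$ such that
\begin{equation}
\label{e_crit}
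|W(t)|\le C\left(|B_1(t)|^2+\dots+|B_{m-1}(t)|^2\right)
\end{equation}
for all $t$ near $0\in\C^{m-1}$.
\end{theorem}

There are no restrictions on $n$ or $m$, and no genericity assumptions.
Theorem \ref{t_crit} is proved in Section \ref{s_proof}.
In Section \ref{s_low}, we solve inequality (\ref{e_crit}) for the two lowest multiplicities.
At a true branch point, let $p$ denote the least index such that $m\nmid p$ and $c_p\ne0$.

\begin{theorem}
\label{t_low}
Suppose that $X$ has a true branch point.
\begin{enumerate}
\item If $m=2$, then $X$ is minimizing among disks if and only if $c_p\cdot c_p=0$.
\item If $m=3$, then $X$ is minimizing among disks if and only if $c_i\cdot c_l=0$ for all
$i$, $l$ not divisible by $3$ such that $i+l\le 2p+2$.
\end{enumerate}
\end{theorem}

In both cases, the condition of Micallef and White reads $c_p\cdot c_p=0$.
Hence it is sufficient for $m=2$ and insufficient for $m=3$.
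From multiplicity three on, the genus of the competitors also matters.

\begin{theorem}
\label{t_genus}
The minimal surface $X(z)=(z^3-32\bar z^9,\ z^4+27\bar z^8)$ is injective near $0$ and minimizing among disks.
For every $r>0$, there is a surface of genus three with the same boundary as $X|_{D_r}$ and with smaller area.
\end{theorem}

Thus a solution of the classical Plateau problem can have an isolated singularity that no calibration accounts for.
For competitors of arbitrary genus, we obtain only a sufficient condition.
It is given in Section \ref{s_all}, and it implies Theorem \ref{t_white}.
This setting is that of area minimizing integral currents, whose two-dimensional interior singularities
are branch points and self-intersections by a theorem of Chang \cite{Chang}.
Minimizing currents with complicated singularities were constructed in \cite{DDH} by perturbing the metric.
Our metric is always Euclidean.
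We do not discuss boundary branch points, which Gao \cite{Gao} has recently excluded for least area disks in $\R^3$.

\subsection{Acknowledgements}
Several ideas used below are borrowed, besides regluing.
Cutting and pasting at a branch point goes back to Osserman \cite{Osserman}.
Infinitesimally, our deformations are the forced Jacobi fields of B\"ohme and Tromba \cite{BT}.
Higher variations at branch points in $\R^3$ were studied by Beeson \cite{Beeson} and Tromba \cite{Tromba}.
The $F_i$ are Faber polynomials, and the $w_{il}$ are Grunsky coefficients up to normalization \cite{Pommerenke}.
Lemma \ref{l_var} is a variational formula of the Schiffer--Rauch type.
The Wronskian of Lemma \ref{l_wr} is familiar from proofs of Davenport's bound, cf.\ \cite{Zannier}.
Writing a change of area in terms of $\bar\d$, as in Section \ref{s_all}, is in the spirit of Micallef \cite{Micallef}.

\section{Regluing of a branch point}
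\label{s_reg}

{\footnotesize
This section describes the surgery, its effect on energy, and its dependence on parameters.
}

\subsection{Definition and examples}
Let $T$ be the union of the segments joining $0$ to the critical values of $f_t$.
Both $f_t$ and $z^m$ are connected $m$-fold coverings over $\C-T$.
Therefore,
$$
S_t(\zeta)=f_t(\zeta)^{1/m}=\zeta+O(1/\zeta)
$$
maps the complement of $f_t^{-1}(T)$ conformally onto the complement of the star $\{z^m\in T\}$.
We call $S_t^{-1}$ the {\em regluing} with parameter $t$.
It cuts the $z$-plane along the star and pastes the banks so that $z^m$ becomes $f_t$.
For $m=2$, this is the map $j$.

Rescaling $z$ and $\lambda$, we assume from now on that $\Phi$ is holomorphic for $|z|<3$.
A function $u$ holomorphic near the circle $|\zeta|=1$ splits uniquely as $u_++u_-$,
where $u_+$ is holomorphic inside, and $u_-$ is holomorphic outside and vanishes at infinity.
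We write $\Res$ for $\frac1{2\pi i}\oint$ over this circle.
For small $t$, split
$$
\Phi\circ S_t=\Phi_++\Phi_-,\qquad \Phi_+=\sum c_iF_i,\quad \Phi_-=\sum c_iR_i .
$$
The part $\Phi_-$ is the defect mentioned in the introduction.
Since $w_{il}=\Res R_i\,dF_l$, we have
$$
W=\Res\Phi_-\cdot d\Phi_+,\qquad B_j=\Res\Phi_-\,dF_j .
$$
In particular, series (\ref{e_WB}) define holomorphic functions near $t=0$, and these vanish at $0$.

We record a few properties of the coefficients.
Put $z=S_t(\zeta)$.
The forms $F_i\,dF_l$ and $R_i\,dR_l$ have zero residue.
Hence $w_{il}=\Res R_i\,d(z^l)$, which means that
\begin{equation}
\label{e_laurent}
R_i=\sum_{j\ge1}\frac{w_{ij}}j\,z^{-j},\qquad \Phi_-=\sum_{j\ge1}\frac{B_j}j\,z^{-j}.
\end{equation}
The identity $\Res z^id(z^l)=0$ gives $w_{il}=w_{li}$.
If $m\mid i$, then $R_i=0$.
Thus $w_{il}=0$ whenever $m$ divides $i$ or $l$.

Give $t_k$ the weight $k$, and set $\|t\|=\max_k|t_k|^{1/k}$.
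Rescaling $\zeta$ shows that $w_{il}$ is weighted homogeneous of weight $i+l$.
A holomorphic germ, all of whose terms have weight at least $k$, is $O(\|t\|^k)$.

\begin{example}
\label{ex_w}
Let $m=3$ and $t=(0,b)$. Then
$$
z^4=\zeta^4+\tfrac43b\zeta+\tfrac29b^2\zeta^{-2}-\tfrac4{81}b^3\zeta^{-5}+\cdots,\qquad F_5=\zeta^5+\tfrac53b\zeta^2,
$$
so that $w_{45}=\frac{40}{81}b^3$.
\end{example}

\subsection{The energy of a reglued surface}
A {\em competitor} for $X|_{D_r}$ is a map $Y\in W^{1,2}(\Sigma,\R^n)$ with boundary values $X$.
Here $\Sigma$ is a compact connected oriented surface, whose boundary is identified with $\d D_r$
by an orientation preserving diffeomorphism.
Write $A(Y)$ for the area of $Y$, and set $A_r=A(X|_{D_r})$.
Since area is continuous on $W^{1,2}$, it suffices to test minimality on smooth competitors.

Given a conformal structure on $\Sigma$, the energy $E(Y)=\frac12\int|\nabla Y|^2$ is at least $A(Y)$.
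Conversely, let $Y$ be smooth, fix a metric $g_0$ on $\Sigma$, and take $\delta>0$.
The map $Y$ is $1$-Lipschitz for the metric $|dY|^2+\delta g_0$.
In the conformal structure of this metric, $E(Y)$ is therefore at most the area of the metric, and so
\begin{equation}
\label{e_morrey}
E(Y)\le A(Y)+o(1)\qquad(\delta\to0).
\end{equation}

\begin{lemma}
\label{l_energy}
Let $\Sigma$ carry a conformal structure, and let $\Phi_+:\Sigma\to\C^n$ be any holomorphic map, smooth up to the boundary.
Set $\Phi_-=\Phi-\Phi_+$ on $\d\Sigma$.
Then every competitor $Y$ on $\Sigma$ satisfies
\begin{multline*}
E(Y)-A_r=\frac12\Im\oint_{\d\Sigma}\Phi_-\cdot d\Phi_+\\
-\frac12\oint_{\d\Sigma}\Re\Phi_-\cdot d\Im\Phi_-+E(Y-\Re\Phi_+).
\end{multline*}
\end{lemma}

\begin{proof}
Write $\Phi_\pm=u_\pm+iv_\pm$.
Green's formula and the Cauchy--Riemann equations give
$$
E(Y)=\frac12\oint u_+\cdot dv_++\oint u_-\cdot dv_++E(Y-u_+).
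$$
Since $X$ is conformal, they also give $A_r=\frac12\oint(u_++u_-)\cdot d(v_++v_-)$.
Subtract, and use $\oint u_+\cdot dv_-=-\oint v_-\cdot du_+$.
\end{proof}

Suppose, in particular, that $\Sigma$ is a disk in the $\zeta$-plane, and that $\Phi_-$ extends holomorphically
to the outside of $\Sigma$ and vanishes at infinity.
Green's formula for the outside turns Lemma \ref{l_energy} into
\begin{equation}
\label{e_energy}
E(Y)-A_r=\pi\Re W+\frac12\int_{\C-\Sigma}|\Phi_-'|^2+E(Y-\Re\Phi_+),
\end{equation}
where $W=\frac1{2\pi i}\oint\Phi_-\cdot d\Phi_+$.
Only the first term on the right can be negative.

\subsection{Moving the critical values}
The next formula applies to regluings as well as to more general changes of coordinate.

\begin{lemma}
\label{l_var}
Let $S(\zeta)=\zeta+O(1/\zeta)$ be holomorphic near $\{|\zeta|\ge1\}$, with $S'\ne0$ there, and with $|S|<3$ on the unit circle.
Suppose that $S$ depends smoothly on a parameter $s$, and set $v=\d_sS/S'$.
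Let $u$ and $\tilde u$ be compositions with $S$ of two fixed holomorphic functions on $\{|z|<3\}$.
Then
$$
\frac d{ds}\Res u_-\,d\tilde u_+=\Res v\,u_+'\tilde u_+'\,d\zeta .
$$
\end{lemma}

\begin{proof}
We have $\d_su=vu'$ and $\d_s\tilde u=v\tilde u'$.
Two parts with the same sign have zero residue pairing.
Hence the derivative equals
\begin{align*}
\Res(\d_su\,d\tilde u_+-\d_s\tilde u\,du_-)&=\Res v\,(u'\tilde u_+'-\tilde u'u_-')\,d\zeta\\
&=\Res v\,(u_+'\tilde u_+'-u_-'\tilde u_-')\,d\zeta .
\end{align*}
The function $vu_-'\tilde u_-'$ is holomorphic outside the circle and is $O(\zeta^{-5})$, so it contributes nothing.
\end{proof}

For $S=S_t$, write $f=f_t$, and let $\dot f$ be a variation of $f$, i.e.\ any polynomial of degree at most $m-2$.
Then $v=\dot f/f'$.
If $f'$ has simple roots, we obtain
\begin{equation}
\label{e_rauch}
dw_{il}(\dot f)=\sum_{f'(a)=0}\frac{F_i'(a)F_l'(a)}{f''(a)}\,\dot f(a).
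\end{equation}
By homogeneity, $t$ need not be small here.
The $m-1$ values $\dot f(a)$ are arbitrary.
Thus $dw_{il}\ne0$ as soon as $F_i'F_l'$ is nonzero at one critical point of $f$.

By an {\em arc} we mean a holomorphic germ $\tau\mapsto t(\tau)$ with $t(0)=0$.

\begin{corollary}
\label{c_order}
Suppose that $B_1,\dots,B_{m-1}$ are $O(\tau^k)$ along an arc.
Then all $B_l$ are $O(\tau^k)$ along this arc.
\end{corollary}

\begin{proof}
The polynomials $F_1',\dots,F_{m-1}'$ have degrees $0,\dots,m-2$ and constant leading coefficients.
Therefore, $F_l'\equiv\sum_{j<m}e_{lj}(t)F_j'$ modulo $f'$, where $e_{lj}$ are polynomials.
By Lemma \ref{l_var}, we have $dB_l(\dot f)=\Res(\dot f/f')\Phi_+'F_l'\,d\zeta$, and multiples of $f'$ do not affect this residue.
It follows that $dB_l=\sum_{j<m}e_{lj}\,dB_j$.
Integrate along the arc.
\end{proof}

\section{The proof of Theorem \ref{t_crit}}
\label{s_proof}

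{\footnotesize
Testing on regluings shows that (\ref{e_crit}) is necessary.
For the converse, we deform an arbitrary competing disk into a regluing, with an error quadratic in the defect.
}

\subsection{Necessity}
We need the following result of Lejeune-Jalabert and Teissier \cite{LT}.

\begin{theorem}[Valuative criterion]
\label{t_val}
Let $g,g_1,\dots,g_N$ be holomorphic germs at $0\in\C^d$.
Suppose that, along every arc, the order of vanishing of $g$ is at least the minimum of the orders of $g_1,\dots,g_N$.
Then $|g|\le C\max|g_\nu|$ near $0$, for some $C$.
\end{theorem}

Assume that $X|_{D_r}$ has least area among disks.
We may take $r<1$.
Consider an arc, along which $B_1,\dots,B_{m-1}$ are $O(\tau^k)$.
The defect $\Phi_-$ is a holomorphic function of $(\tau,z)$ for small $\tau$ and $|z|>r/4$.
By (\ref{e_laurent}) and Corollary \ref{c_order}, it is divisible by $\tau^k$.

Let $\Sigma$ be the disk bounded by $S_t^{-1}(\d D_r)$.
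Fix a smooth function $\eta(z)$ equal to $1$ near $|z|=r$ and to $0$ for $|z|\le r/2$.
The map $Y=\Re\Phi_++\eta\Re\Phi_-$ is a competitor on $\Sigma$; its second term is extended by zero across the cut.
By (\ref{e_energy}),
$$
0\le A(Y)-A_r\le\pi\Re W(t(\tau))+O(|\tau|^{2k}).
$$
The function $W(t(\tau))$ is holomorphic and vanishes at $0$.
If its order were less than $2k$, the right-hand side would be negative for some small $\tau$.
Hence $W=O(\tau^{2k})$.
Theorem \ref{t_val}, applied to $W$ and the squares of the components of $B_1,\dots,B_{m-1}$, gives (\ref{e_crit}).

\subsection{Sufficiency}
Assume (\ref{e_crit}).
Let $r$ be small, and let $Y:D_{r/2}\to\R^n$ be a smooth competitor for $X|_{D_{r/2}}$.
Extend $Y$ to $D_r$ by $X$.
All constants below are independent of $r$, $Y$ and $\delta$.

{\em Step 1: uniformization.}
Equip $D_{r/2}$ with the conformal structure used in (\ref{e_morrey}), and keep the standard structure on the rest of the plane.
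By the measurable Riemann mapping theorem \cite{AB}, there is a quasiconformal map $\Psi:\C\to\C$
that takes this structure to the standard one and satisfies $\Psi(z)=z+O(1/z)$.
It is univalent for $|z|>r/2$.
Set $\Sigma=\Psi(D_r)$ and $S=\Psi^{-1}$.
The classical estimates for univalent functions \cite{Pommerenke} give
$$
\Sigma\subset\{|\zeta|\le2r\},\qquad |S(\zeta)-\zeta|\le Cr^2\quad\text{for }|\zeta|\ge\tfrac12 .
$$
Thus $S$ is close to the identity on the unit scale, however wild $Y$ is.

Split $\Phi\circ S=\Phi_++\Phi_-$.
The part $\Phi_-$ is holomorphic outside $\Psi(D_{r/2})$.
Set
$$
W_S=\Res\Phi_-\cdot d\Phi_+,\qquad N=\max_{|\zeta|=1/2}|\Phi_-|,\qquad I=\int_{|\zeta|>2r}|\Phi_-'|^2 .
$$
Formula (\ref{e_energy}) gives
\begin{equation}
\label{e_low}
E(Y\circ S)-A_r\ge\tfrac12I-\pi|W_S| .
\end{equation}

{\em Step 2: deformation into a regluing.}
We claim that $|W_S|\le CN^2$.
Apply $\lambda$ to the splitting of $\Phi\circ S$.
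Since $S=\zeta+O(1/\zeta)$, we get
$$
S^m=f_t+\alpha,\qquad \alpha=\lambda\circ\Phi_-,
$$
for some $t\in\C^{m-1}$.
Here $t=O(r^2)$.
For $|\zeta|\ge\frac12$, the function $\alpha$ is both $O(r^2)$ and $O(N)$.
Consider the family
$$
S^{(s)}=(f_t+s\alpha)^{1/m},\qquad 0\le s\le1,
$$
which joins $S_t$ to $S$ and stays close to the identity for $|\zeta|\ge\frac12$.
Let $\Phi^s_\pm$ be the two parts of $\Phi\circ S^{(s)}$.

On the circle $|\zeta|=\frac12$, we have $\Phi\circ S^{(s)}-\Phi\circ S=O(N)$.
Taking Cauchy integrals over this circle, we see that $\Phi^s_-$ and $(\Phi^s_-)'$ are $O(N)$ on the unit circle.
For $s=0$, this gives $B_j(t)=O(N)$ for all $j<m$.
Hence $W(t)=O(N^2)$ by (\ref{e_crit}).

Next we use that $X$ is conformal.
The derivative of $\Phi\circ S^{(s)}$ is isotropic, so that, on the unit circle,
$$
(\Phi^s_+)'\cdot(\Phi^s_+)'=-(\Phi^s_-)'\cdot(2\Phi^s_++\Phi^s_-)'=O(N).
$$
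The field $v=\d_sS^{(s)}/(S^{(s)})'$ is also $O(N)$ there.
By Lemma \ref{l_var}, the $s$-derivative of $\Res\Phi^s_-\cdot d\Phi^s_+$ is $O(N^2)$.
Thus $W_S=W(t)+O(N^2)=O(N^2)$, as claimed.

{\em Step 3: comparison of scales.}
Write $\Phi_-=\sum_{j\ge1}\beta_j\zeta^{-j}$.
Then $N\le\sum2^j|\beta_j|$ and $I=\pi\sum j|\beta_j|^2(2r)^{-2j}$.
By the Cauchy--Schwarz inequality,
$$
N^2\le\frac I\pi\sum_{j\ge1}\frac{(4r)^{2j}}j\le Cr^2I .
$$
Hence $|W_S|\le Cr^2I$, and the right-hand side of (\ref{e_low}) is nonnegative if $r$ is small enough.
On $\Psi(D_r-D_{r/2})$, the energy of $Y\circ S$ equals $A_r-A_{r/2}$.
On $\Psi(D_{r/2})$, it is bounded by (\ref{e_morrey}).
Letting $\delta\to0$, we obtain $A(Y|_{D_{r/2}})\ge A_{r/2}$.
Theorem \ref{t_crit} is proved.

\subsection{Invariance and finite determinacy}
Inequality (\ref{e_crit}) involves only the complex geometry of $\Phi$.

\begin{corollary}
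Let $M\in O(n,\C)$ and $\kappa\in\C-\{0\}$.
If $\Re\Phi$ is minimizing among disks, then so is $\Re(\kappa M\Phi)$.
In particular, so are all associate surfaces.
\end{corollary}

\begin{proof}
The map $\kappa M\Phi$ is in normal form for the functional $\lambda\circ(\kappa M)^{-1}$.
The functions $W$ and $B_j$ are replaced with $\kappa^2W$ and $\kappa MB_j$.
\end{proof}

\begin{corollary}
Suppose that $\Phi$ is injective near $0$.
Then there is an integer $k$ with the following property.
A minimal surface in normal form that has the same coefficients $c_i$ for $i\le2k$ is minimizing among disks if and only if $X$ is.
\end{corollary}

\begin{proof}
We first show that $0$ is an isolated common zero of $B_1,\dots,B_{m-1}$.
Otherwise they vanish along a non-constant arc, and then $\Phi_-=0$ along this arc by Corollary \ref{c_order}.
For small $t$ on the arc, $\Phi_+$ extends $\Phi\circ S_t$ across the cut.
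By the identity theorem, it maps a small disk containing the cut into the curve parameterized by $\Phi$.
Since $\Phi$ is the normalization of this curve, $\Phi_+$ lifts to a holomorphic extension of $S_t$.
Thus $S_t$ is entire, which forces $S_t(\zeta)=\zeta$ and $t=0$, a contradiction.

By the Nullstellensatz, $\sum_{j<m}|B_j|\ge C^{-1}\|t\|^k$ for some $k\ge m$.
Changing $c_i$ for $i>2k$ changes $W$ and $B_j$ by $O(\|t\|^{2k+1})$, and this does not affect the validity of (\ref{e_crit}).
\end{proof}

\section{Branch points of low multiplicity}
\label{s_low}

{\footnotesize
Here we make the criterion explicit and prove Theorems \ref{t_low} and \ref{t_genus}.
The branch point is assumed to be true, so that the index $p>m$ is defined.
}

\subsection{A Wronskian}
All the non-vanishing statements that we need come from the polynomial
$$
V_i=if'F_i-mfF_i' .
$$

\begin{lemma}
\label{l_wr}
Suppose that $R_i\ne0$, and let $j$ be the order of vanishing of $R_i$ at infinity.
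Then $V_i$ is a nonzero polynomial of degree $m-1-j$.
In particular, $j\le m-1$, and $f'$ does not divide $F_i'$.
\end{lemma}

\begin{proof}
The function $u=f^{i/m}$ satisfies $if'u=mfu'$.
Hence $V_i=mfR_i'-if'R_i$.
If $R_i=\beta\zeta^{-j}+\cdots$, then the leading term of $V_i$ is $-m(i+j)\beta\zeta^{m-1-j}$.
If $f'$ divided $F_i'$, then it would divide $V_i$, whose degree is smaller than that of $f'$.
\end{proof}

The equality $R_i=0$ means that $f^i=F_i^m$.
This is impossible if $m\nmid i$ and $f$ has simple roots.
If $i$ is coprime to $m$, it implies that $f$ is an $m$-th power, so that $t=0$.

\begin{proposition}
\label{p_general}
\begin{enumerate}
\item If $X$ is minimizing among disks, then $c_p\cdot c_p=0$.
\item Let $p$ be coprime to $m$. Then
\begin{equation}
\label{e_Blow}
|B_1|+\dots+|B_{m-1}|\ge C^{-1}\|t\|^{p+m-1}
\end{equation}
near $0$.
If, moreover, $c_i\cdot c_l=0$ for all $i$, $l$ not divisible by $m$ such that $i+l<2(p+m-1)$, then $X$ is minimizing among disks.
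\end{enumerate}
\end{proposition}

Part (1) is contained in the theorem of Micallef and White. We include the short proof.

\begin{proof}
(1) Choose $t$ so that $f$ and $f'$ have simple roots.
By Lemma \ref{l_wr} and formula (\ref{e_rauch}), we have $dw_{pp}\ne0$.
Thus $w_{pp}$ is a nonzero polynomial of weight $2p$.
Since
$$
W=(c_p\cdot c_p)w_{pp}+O(\|t\|^{2p+1}),\qquad B_j=O(\|t\|^{p+1}),
$$
inequality (\ref{e_crit}) forces $c_p\cdot c_p=0$.

(2) By Lemma \ref{l_wr} and (\ref{e_laurent}), the polynomials $w_{p1},\dots,w_{p,m-1}$ have no common zero except $0$.
By homogeneity, $\max_{j<m}\|t\|^{-p-j}|w_{pj}(t)|$ is bounded below by a positive constant.
Now (\ref{e_Blow}) follows from $B_j=c_pw_{pj}+O(\|t\|^{p+j+1})$.
The last assumption gives $W=O(\|t\|^{2(p+m-1)})$, hence (\ref{e_crit}).
\end{proof}

\subsection{The proof of Theorem \ref{t_low}}
For $m=2$, the conditions in the two parts of Proposition \ref{p_general} coincide, and there is nothing more to prove.

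Let $m=3$.
We have $B_1=c_pw_{p1}+O(\|t\|^{p+2})$ and $B_2=O(\|t\|^{p+2})$.
Together with (\ref{e_Blow}), this shows that (\ref{e_crit}) is equivalent to
\begin{equation}
\label{e_three}
|W|\le C\left(|w_{p1}|^2+\|t\|^{2p+4}\right).
\end{equation}
Let $W_k$ be the part of $W$ of weight $k$.
For $k\le2p+3$, at most one pair $i\le l$ contributes a term $(c_i\cdot c_l)w_{il}$ to $W_k$:
$$
\begin{array}{c|cccc}
k&2p&2p+1&2p+2&2p+3\\ \hline
p\equiv1\bmod3&(p,p)&(p,p+1)&(p+1,p+1)&(p,p+3)\\
p\equiv2\bmod3&(p,p)&\text{none}&(p,p+2)&(p,p+3)
\end{array}
$$

Suppose that the condition of the theorem holds.
Then $W_k=0$ for $k\le2p+2$.
To estimate $W_{2p+3}$, substitute $F_p=z^p-R_p$ and $f=z^3$ into the identity $\Res F_p^2\,df=0$.
By (\ref{e_laurent}), we obtain
$$
w_{p,p+3}=\frac{p+3}2\,w_{p1}w_{p2} .
$$
Thus $|W_{2p+3}|\le C|w_{p1}|\,\|t\|^{p+2}$, and (\ref{e_three}) follows.

Conversely, assume (\ref{e_three}).
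Replace $t$ with $(\tau^2t_2,\tau^3t_3)$, and let $\tau\to0$.
We find that $W_{2p}=W_{2p+1}=0$ and that $|W_{2p+2}|\le C|w_{p1}|^2$ everywhere.
Hence the differentials of these three polynomials vanish at every zero of $w_{p1}$.

The polynomial $w_{p1}$ is the coefficient of $1/\zeta$ in $\zeta^p(1+t_2\zeta^{-2}+t_3\zeta^{-3})^{p/3}$.
By the binomial formula, it contains every monomial of weight $p+1$ with a nonzero coefficient.
Since $p+1\ge5$, one of these monomials involves $t_3$.
Therefore, $w_{p1}$ has a zero $t^*$ with $t^*_2=1$.

At $t^*$, the polynomial $f'$ has two simple roots.
If $3\nmid l$, then $F_l'$ is nonzero at one of them at least, by Lemma \ref{l_wr}.
Since $w_{p1}(t^*)=0$, the same lemma shows that $V_p$ is a nonzero constant.
Hence $F_p'$ is nonzero at both roots.
Every pair $(i,l)$ in the table has $i=p$ or $i=l$, so that $dw_{il}(t^*)\ne0$ by (\ref{e_rauch}).
It follows that $c_i\cdot c_l=0$ for the pairs in the first three columns.
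Theorem \ref{t_low} is proved.

\subsection{Two examples}
\label{s_ex}
It is convenient to use the linear coordinates $a_1$, $a_2$, $b_1$, $b_2$, $h_1,\dots,h_{n-4}$ on $\C^n$ defined by
$$
x=\bigl(a_1+b_1,\ -i(a_1-b_1),\ a_2+b_2,\ -i(a_2-b_2),\ 2h_1,\dots,2h_{n-4}\bigr).
$$
Identifying $\R^n$ with $\C^2\times\R^{n-4}$, we have
$$
\Re x=(a_1+\bar b_1,\ a_2+\bar b_2,\ 2\Re h),\qquad \tfrac14\,x\cdot x=a_1b_1+a_2b_2+\sum h_k^2 .
$$
For $n=4$, holomorphic functions $a_1$, $a_2$, $b_1$, $b_2$ of $z$ define a minimal surface if $a_1'b_1'+a_2'b_2'=0$.
If $a_1=z^m$, then this surface is in normal form.

Suppose that $a_1=z^m$, $a_2=z^{m+1}$ and $b_1,b_2=O(z^{m+2})$.
Then $X$ is injective near $0$.
Indeed, let $X(z)=X(y)$ with $z\ne y$, and set $\rho=\max(|z|,|y|)$.
Both polynomials $(z^m-y^m)/(z-y)$ and $(z^{m+1}-y^{m+1})/(z-y)$ are then $O(\rho^{m+1})$.
They are homogeneous of degree at most $m$ and have no common zero except the origin, so $\rho$ cannot be small.

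\begin{example}
The minimal surface $(z^3-10\bar z^6,\ z^4+9\bar z^5)$ has $p=4$ and $c_4\cdot c_4=0$.
Thus it satisfies the condition of Micallef and White.
However, $c_4\cdot c_5=18$, so it is not minimizing among disks.
The regluing of Example \ref{ex_w} shows this directly: it gives $W=\frac{160}9b^3$, while the defect is $O(b^2)$.
\end{example}

\begin{proof}[Proof of Theorem \ref{t_genus}]
Here $a_1=z^3$, $a_2=z^4$, $b_1=-32a_1^3$ and $b_2=27a_2^2$.
The surface is minimal, and it is injective near $0$ by the remark above.
We have $p=4$, $c_4\cdot c_4=0$ and $c_5=0$.
By Theorem \ref{t_low}, the surface is minimizing among disks.

We now paste the three sheets together so as to create handles.
Fix $r>0$. For small $s>0$, set
$$
\Sigma=\{(a_1,a_2)\in\C^2\ |\ a_2^3=a_1^4+s,\ |a_1|\le r^3\}.
$$
This is a triple covering of a disk, totally ramified over four points.
It has genus three and one boundary circle.
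For $r/2\le|z|\le r$, parameterize it by
$$
a_1=z^3,\qquad a_2=z^4(1+sz^{-12})^{1/3}.
$$
Let $\Phi_+:\Sigma\to\C^4$ be given by $a_1$, $a_2$, $b_1=-32a_1^3$ and $b_2=27a_2^2$.
Up to $O(s^2)$, the difference $\Phi_-=\Phi-\Phi_+$ has $a_2$-component $-\frac s3z^{-8}$ and $b_2$-component $-18sz^{-4}$.
Its other components vanish.
Therefore,
\begin{align*}
\Phi_-\cdot d\Phi_+&=2\left(-\tfrac s3z^{-8}\cdot216z^7-18sz^{-4}\cdot4z^3\right)dz+O(s^2)\\
&=-288s\,\frac{dz}z+O(s^2).
\end{align*}
Take $Y=\Re\Phi_++\eta\Re\Phi_-$ with a cut-off function $\eta$ as before.
Lemma \ref{l_energy} gives $A(Y)-A_r\le-288\pi s+O(s^2)$, which is negative for small $s$.
\end{proof}

\subsection{Some questions}
Theorem \ref{t_crit} settles the local problem for disks, but we do not have a criterion for all surfaces.
Is the condition $c_p\cdot c_p=0$ still sufficient for $m=2$?
The first case that we cannot decide is $(z^2-6\bar z^5,\ z^3+5\bar z^4)$.
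It would also be interesting to solve inequality (\ref{e_crit}) explicitly for $m\ge4$,
and to find its analog in a Riemannian manifold.

\section{Competitors of arbitrary genus}
\label{s_all}

{\footnotesize
We give an algebraic condition, under which no change of topology can save area, and deduce Theorem \ref{t_white}.
The role of the defect is now played by the antiholomorphic derivative of a harmonic extension.
}

\subsection{Strongly null curves}
Conformality of $X$ means that the quadratic form $dx\cdot dx$ on $\C^n$ vanishes on the smooth part of the curve parameterized by $\Phi$.
Let us say that $\Phi$ is {\em strongly null} if, near $0\in\C^n$, there is a finite decomposition
\begin{equation}
\label{e_null}
dx\cdot dx=\sum_\nu\left(K_\nu\,\sigma_\nu+dK_\nu\,\theta_\nu\right).
\end{equation}
Here $K_\nu$ are holomorphic functions with $K_\nu\circ\Phi=0$, the $\theta_\nu$ are holomorphic $1$-forms,
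the $\sigma_\nu$ are holomorphic quadratic forms, and the products of $1$-forms are symmetric.
Equivalently, $dx\cdot dx$ vanishes in the symmetric square of the module of K\"ahler differentials of the curve.
For a complex curve, $\Phi$ lies in an isotropic subspace, and (\ref{e_null}) holds with linear functions $K_\nu$.

\begin{theorem}
\label{t_null}
If $\Phi$ is strongly null, then $X$ is minimizing among all surfaces.
\end{theorem}

\begin{proof}
Let $r$ be small, and set $\rho=\max_{D_r}|\Phi|$.
Take any $\Sigma$ bounded by $\d D_r$, with any smooth conformal structure.
Let $U:\Sigma\to\C^n$ be the harmonic map with boundary values $\Phi$.
It is smooth up to the boundary, and $|U|\le\rho$.
By (\ref{e_morrey}) and the Dirichlet principle, it suffices to prove that $E(\Re U)\ge A_r$.

The integrals below are conformally invariant.
We write them in a local coordinate $\zeta$, and $\|\cdot\|_2$ denotes the $L^2$ norm.
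All constants are independent of $r$ and $\Sigma$.
Set $N=\|U_{\bar\zeta}\|_2$.
By Stokes' theorem, $\int(|U_\zeta|^2-|U_{\bar\zeta}|^2)$ depends only on the boundary values, so it equals $2A_r$.
Hence
\begin{equation}
\label{e_U}
E(\Re U)=\frac12\int\left|U_\zeta+\overline{U_{\bar\zeta}}\right|^2=A_r+N^2+\Re\int U_\zeta\cdot U_{\bar\zeta}.
\end{equation}
We will show that the last integral is at most $C\rho N^2$ in absolute value.

Consider one term $K\sigma+dK\,\theta$ of (\ref{e_null}), and set $\chi=K\circ U$.
The function $\chi$ vanishes on $\d\Sigma$, so that $\|\chi_\zeta\|_2=\|\chi_{\bar\zeta}\|_2$.
Let $\ell$ be the linear part of $K$ at $0$.
Since $\ell\circ U$ is harmonic, integration by parts shows that $\chi_{\bar\zeta}$ is orthogonal to $\ell(U_{\bar\zeta})$ in $L^2$.
On the other hand, $|\chi_{\bar\zeta}-\ell(U_{\bar\zeta})|\le C\rho|U_{\bar\zeta}|$.
It follows that
\begin{equation}
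\label{e_chi}
\|\nabla\chi\|_2\le C\rho N .
\end{equation}
Next, the identity $\Delta|U|^2=2|\nabla U|^2$ gives
$$
\int|\chi|^2|\nabla U|^2=-\frac12\int\nabla|\chi|^2\cdot\nabla|U|^2\le2\rho\int|\chi|\,|\nabla\chi|\,|\nabla U| .
$$
Therefore,
\begin{equation}
\label{e_poinc}
\|\chi\nabla U\|_2\le2\rho\|\nabla\chi\|_2 .
\end{equation}

Evaluate (\ref{e_null}) on the pair of vectors $U_\zeta$, $U_{\bar\zeta}$.
The contribution of our term to $\int U_\zeta\cdot U_{\bar\zeta}$ is
$$
\int\chi\,\sigma(U_\zeta,U_{\bar\zeta})+\frac12\int\chi_\zeta\,\theta(U_{\bar\zeta})+\frac12\int\chi_{\bar\zeta}\,\theta(U_\zeta).
$$
Stokes' theorem, applied to the form $\chi\,U^*\theta$, gives
$$
\int\chi_{\bar\zeta}\,\theta(U_\zeta)=\int\chi_\zeta\,\theta(U_{\bar\zeta})+\int\chi\,d\theta(U_\zeta,U_{\bar\zeta}).
$$
Thus the contribution is bounded by $C(\|\chi\nabla U\|_2+\|\nabla\chi\|_2)N$.
By (\ref{e_chi}) and (\ref{e_poinc}), this is at most $C\rho N^2$.
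Summing over $\nu$ and returning to (\ref{e_U}), we obtain $E(\Re U)\ge A_r+(1-C\rho)N^2$.
It remains to choose $r$ so that $C\rho\le1$.
\end{proof}

\subsection{Non-holomorphic minimizers}
We use the coordinates of Section \ref{s_ex}.

\begin{proof}[Proof of Theorem \ref{t_white}]
Define $\Phi$ by
$$
a_1=z^2,\quad a_2=z^3,\quad b_1=-4a_2^3+g(a_1),\quad b_2=3a_1^4,\quad h_k=a_1^{k+4},
$$
where $g$ is the polynomial such that
$$
g(0)=0,\qquad g'(a)=-\sum_{k=1}^{n-4}(k+4)^2a^{2k+6}.
$$
For $n=4$, we have $g=0$, and $X=\Re\Phi$ is the surface displayed in the theorem.
The functions $b_1+4a_2^3-g(a_1)$, $b_2-3a_1^4$ and $h_k-a_1^{k+4}$ vanish on the curve.
Modulo their differentials, we have
$$
\tfrac14\,dx\cdot dx=da_1\,db_1+da_2\,db_2+\sum dh_k^2\equiv12\,(a_1^3-a_2^2)\,da_1\,da_2 .
$$
The function $a_1^3-a_2^2$ also vanishes on the curve.
Hence $X$ is conformal, and $\Phi$ is strongly null.
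By Theorem \ref{t_null}, the surface $X$ is minimizing among all surfaces.
It is injective near $0$ by Section \ref{s_ex}, so its branch point is true.

The components $a_1$, $a_2$, $b_1$, $b_2$, $h_k$ vanish at $0$ to the distinct orders $2$, $3$, $9$, $8$, $2k+8$.
Therefore, the vectors $\Phi'(z)$ span $\C^n$.
In particular, $X$ lies in no hyperplane.
Suppose that the image of $X$ is a complex curve for an orthogonal complex structure $J$.
Then $X$ is holomorphic or antiholomorphic with respect to $J$, and all vectors $\Phi'(z)$ lie in one eigenspace of $J$.
This eigenspace is isotropic, and $\C^n$ is not, a contradiction.
\end{proof}

The same phenomenon occurs near every injectively parameterized complex curve.

\begin{corollary}
Let $\Phi_0$ be an injective holomorphic germ with values in an isotropic subspace $L\subset\C^n$, with $\Phi_0(0)=0$.
There is an integer $q$ such that every minimal surface $\Re\Phi$ with $\Phi=\Phi_0+O(z^q)$ is minimizing among all surfaces.
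\end{corollary}

\begin{proof}
Let $\Oc\subset\C\{z\}$ be the local ring of the curve parameterized by $\Phi_0$, and let $\mf$ be its maximal ideal.
Let $M$ be the symmetric square of its module of K\"ahler differentials.
The elements of $M$ that vanish away from the origin form a submodule $M_0$ of finite length.
By Krull's intersection theorem, $M_0\cap\mf^{k-1}M=0$ for some $k\ge2$.

Since $\Phi_0$ is injective, $\Oc$ contains all germs of sufficiently high order.
Hence $z^q\C\{z\}\subset\mf^k$ for some $q$.
If $\Phi=\Phi_0+O(z^q)$, then $\Phi=H\circ\Phi_0$ for a holomorphic embedding $H(x)=x+O(|x|^k)$ of a neighborhood of $0$ in $L$ into $\C^n$.
As $L$ is isotropic, the class of $H^*(dx\cdot dx)$ lies in $\mf^{k-1}M$.
As $\Re\Phi$ is conformal, this class lies in $M_0$.
Therefore, it is zero.
The embedding $H$ identifies the two curves, so $\Phi$ is strongly null, and Theorem \ref{t_null} applies.
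\end{proof}

\end{document}
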